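\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\covol}{covol}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\rb}{\overline{\rho}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[Serre's uniformity away from supersingular primes]
{Serre's Uniformity Conjecture over Totally Real Fields\\
away from Supersingular Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Elliptic curves, Serre's uniformity, split Cartan subgroup,
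N\'eron--Tate height, winding quotient}
\subjclass[2020]{Primary 11F80, Secondary 11G05, 11G18, 11G50}

\begin{abstract}
Let $K$ be a totally real field. We show that there is a constant $C_K$ such
that, for every elliptic curve $E/K$ without CM and every prime $p>C_K$, the
representation $\rb_{E,p}$ is surjective unless $E$ has potentially
supersingular reduction at all places above $p$. No semistability is assumed,
and the constant does not depend on the places of additive reduction. The main
step is to solve the split Cartan case of Serre's uniformity problem over every
number field, with a bound depending only on the degree.
\end{abstract}
\maketitle

\section{Introduction}

Fix a number field $K$ with absolute Galois group $G_K$. An elliptic curve $E/K$
and a prime $p$ determine a representation
\[
\rb_{E,p} : G_K \rightarrow \GL(E[p])\cong \GL_2(\F_p).
\]
Serre \cite{Serre} proved that if $E$ has no complex multiplication (CM) over
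$\Qb$, then $\rb_{E,p}$ is surjective once $p$ exceeds a bound depending on $E$.
His uniformity conjecture predicts a bound depending on $K$ alone.

For large $p$, a proper image lies in a Borel subgroup, or in the normalizer of a
split or non-split Cartan subgroup. Over $\Q$, the first case was excluded by
Mazur \cite{Mazur}, and the second by Bilu and Parent \cite{BP}; see also
\cite{BPR}. Over other fields, the Borel case has been analysed by Momose
\cite{Momose95} and by Larson and Vaintrob \cite{LV}. The split Cartan case has
been less tractable. The proof over $\Q$ shows that $j(E)$ is integral and then
applies Runge's method, and both steps are special to very small fields. Le Fourn
\cite{LF} has carried them out for $\Q$-curves over imaginary quadratic fields.
For totally real fields there is the following result.

\begin{thm}[Anni and Siksek {\cite[Theorem 2]{AS}}]\label{thm:AS}
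Given a totally real field $K$ and a finite set $S$ of finite places, one can
compute a constant $C_{K,S}$ and CM elliptic curves $E_1,\dots,E_n$ over $K$ with
this property. Whenever $E/K$ is semistable outside $S$ and $\rb_{E,p}$ fails to
be surjective for a prime $p>C_{K,S}$, it is isomorphic to one of the
$\rb_{E_i,p}$.
\end{thm}

The set $S$ is needed because an image in the normalizer of a Cartan subgroup
defines a quadratic character, which may ramify at the additive places of $E$.
Moreover, the theorem does not exclude a congruence between a curve without CM and
one of the $E_i$. We remove both $S$ and the exceptional alternative at every
prime that is not supersingular.

\begin{thm}\label{thm:main}
Let $K$ be a totally real field or, more generally, a number field not containing
the Hilbert class field of an imaginary quadratic field. There is a constant $C_K$
with the following property. Let $E/K$ be any elliptic curve without CM, and let
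$p>C_K$ be a prime for which $\rb_{E,p}$ is not surjective. Then
\begin{enumerate}[label=\textup{(\roman*)}]
\item $E$ has potentially good supersingular reduction at every place above $p$;
\item if $E$ is semistable at some place above $p$, the image of $\rb_{E,p}$ lies
in the normalizer of a non-split Cartan subgroup.
\end{enumerate}
\end{thm}

This follows from an extension of the theorem of Bilu and Parent to all number
fields.

\begin{thm}\label{thm:split}
For each $d\ge1$ there is a constant $C_d$ with the following property. If $E$ is
an elliptic curve without CM over a number field of degree at most $d$, and $p>C_d$
is prime, then the image of $\rb_{E,p}$ is not contained in the normalizer of a
split Cartan subgroup.
\end{thm}

In particular, for $E$ without CM and $p$ large, the congruence with $E_i$ in
Theorem~\ref{thm:AS} can hold only when $p$ is inert in the CM field of $E_i$.

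We do not prove the full conjecture: our method says nothing about the non-split
Cartan case. Nor do we compute $C_K$ or $C_d$. Turcas \cite{Turcas} has recently
deduced the full conjecture from the Bombieri--Lang conjecture. He also reports
\cite[\S1.4]{Turcas} an announcement by Alp\"oge, without proofs, of both
conjectures; if confirmed, it would subsume Theorems~\ref{thm:main}
and~\ref{thm:split}. Our proofs are unconditional and independent of that work.

Here is the argument in outline. Let $x$ be a point of bounded degree on $X_0(p)$.
The element $\mathcal L$ of the real Hecke algebra with eigenvalues $L(f,1)$
annihilates the trace of $x$ in the Jacobian. The functional equation writes
$\mathcal L$ as $A-wA'$, where $w$ is the Fricke involution and $A$, $A'$ are
positive combinations of Hecke operators, with $A$ essentially of bounded length.
We take the N\'eron--Tate pairing of this relation with $x$. Mumford's inequality
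bounds the contribution of $wA'$ from above. The contribution of $A$ is essentially
the height of $x$, provided that distinct points of $X_0(p)$ are nearly orthogonal.
We prove this near orthogonality by mapping $X_0(p)\times X_0(p)$ to a fourfold
that does not depend on $p$. The resulting height bound contradicts the isogeny
theorem, unless a Galois conjugation reverses the isogeny $x$. Two independent
$p$-isogenies of one curve cannot both be reversed.

Quotients of $J_0(p)$ of rank zero were introduced into the subject by Mazur. They
were applied to the split Cartan case by Momose \cite{Momose84}, and the winding
quotient was used by Merel \cite{Merel}. The closest precedent for our use of
heights is due to Parent \cite{Parent}. Assuming Brumer's conjecture, he combined
the winding quotient with Mumford's inequality \cite{Mumford} to bound the heights
of quadratic points of $X_0(p)$ not coming from $X_0^+(p)(\Q)$. The idea of
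improving a Diophantine inequality on an unramified cover is also an established
one; see for example \cite{MR}. An auxiliary level structure prime to $p$ on a
fixed variety is used, in a different way, in \cite{Turcas}.

\section{Isogenies of elliptic curves}

For the Borel case we quote the following consequence of \cite[Theorem 1]{LV}. We
write $\chi$ for the mod $p$ cyclotomic character.

\begin{thm}[Larson and Vaintrob]\label{thm:LV}
Let $K$ be a number field not containing the Hilbert class field of an imaginary
quadratic field, and let $p$ be sufficiently large in terms of $K$. If $E/K$ is an
elliptic curve and $G_K$ acts on a line in $E[p]$ through a character $\theta$,
then $\theta^{12}=\chi^6$.
\end{thm}

Let $h(E)$ be the absolute logarithmic Weil height of $j(E)$. If $E$ and $E'$ are
linked by an isogeny of degree $n$, then by \cite[Theorem 1.1]{Pazuki}
\begin{equation}\label{eq:paz}
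|h(E)-h(E')|\le 10+12\log n .
\end{equation}
By Gaudron and R\'emond \cite[Th\'eor\`eme 1.4]{GR}, two $\Qb$-isogenous elliptic
curves $E$, $E'$ over a field of degree $d$ are linked by an isogeny of degree at
most $10^7d^2(\max(h_F(E),985)+4\log d)^2$. Here $h_F$ is the stable Faltings
height, which satisfies $12h_F(E)\le h(E)+O(1)$. Thus if $E$ has no CM and
underlies a point of $X_0(p)$ of degree at most $d$, then for $p$ large in terms
of $d$,
\begin{equation}\label{eq:GR}
h(E)\ge \frac{\sqrt p}{300\,d}.
\end{equation}

Write $E\approx E'$ if there is an isogeny $E\to E'$ over $\Qb$ of degree prime to
$p$. A non-cuspidal point $x$ of $X_0(p)$, or of a modular curve covering it,
determines a $p$-isogeny $E_x\to E_x'$. We call $x$ and $y$ \textbf{opposite} if
$E_y\approx E'_x$ and $E_y'\approx E_x$. The next lemma uses the tree that Elkies
\cite{Elkies} attaches to an isogeny class.

\begin{lem}\label{lem:tree}
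Let $E/\Qb$ have no CM, and let $A\ne A'$ be subgroups of order $p$. At least one
of the points $(E,A)$, $(E,A')$ of $X_0(p)$ is opposite to none of its Galois
conjugates.
\end{lem}
\begin{proof}
The $\approx$-classes of curves isogenous to $E$ are the vertices of a tree, whose
edges are given by $p$-isogenies. The subgroup of $G_\Q$ preserving the isogeny
class acts on this tree with finite orbits. It therefore fixes a vertex or the
midpoint of an edge, namely the centre of the subtree spanned by an orbit. If
$x^\sigma$ is opposite to $x$, then $\sigma$ reverses the edge of $x$, and the
midpoint of that edge is its only fixed point. So at most one edge can be reversed.
The subgroups $A$ and $A'$ give different edges.
\end{proof}

\section{Heights on modular curves}

Curves and points are defined over $\Qb$. A sum $\sum_v$ runs over the places of a
sufficiently large number field $F$, with weights $[F_v:\Q_v]/[F:\Q]$. The symbol
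$O_v(1)$ denotes a quantity bounded by a constant which depends on the place of
$\Q$ below $v$, vanishes for almost all such places, and is independent of $p$ and
of the points under consideration. It may depend on the auxiliary level $b$
introduced below.

Let $Y$ be a modular curve, and $n$ the degree of $j:Y\to\mathbb P^1$. Put
$h(x)=h(j(x))$. By the Manin--Drinfeld theorem, the class $[x]$ of $(x)-(c)$ in
$\mathrm{Jac}(Y)(\Qb)\otimes\R$ does not depend on the cusp $c$. We write
$\langle x,y\rangle$ for the N\'eron--Tate pairing of $[x]$ and $[y]$, normalized to
be minus the arithmetic intersection number.

We use potential theory on $Y$ at each place $v$, working on the Berkovich curve
when $v$ is finite \cite{Thuillier,Zhang}. Let $\mu_v$ be $1/n$ times the pull-back
by $j$ of the uniform probability measure on $|j|=1$ if $v$ is infinite, and of the
Dirac mass at the Gauss point if $v$ is finite. Let $\Sigma_v$ be its support. Let
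$g_v(x,y)$ be the symmetric Green function of $\mu_v$. Thus $g_v(x,\cdot)$ has
singularity $-\log|z|_v$ at $x$, has Laplacian $\delta_x-\mu_v$, and has integral
zero against $\mu_v$. For distinct non-cuspidal points,
\begin{equation}\label{eq:neron}
\langle x,y\rangle=\frac{h(x)+h(y)}{n}-\sum_v g_v(x,y).
\end{equation}
Indeed, $\xi=n^{-1}j^*\OO(1)$ with the Weil metric has curvature $\mu_v$ and
self-intersection zero. So $\OO(x)-\xi$ and $\OO(y)-\xi$ are flat, and
\eqref{eq:neron} is the Faltings--Hriljac formula. If $\varphi:Y'\to Y$ is a map of
modular curves over the $j$-line, comparing Laplacians and integrals gives
\begin{equation}\label{eq:pull}
g_v(\varphi(x),y)=\sum_{y'\in\varphi^*(y)}g_v(x,y').
\end{equation}

At an infinite place, write an elliptic curve as $\C/\Lambda$, let $\omega$ be a
shortest non-zero vector of $\Lambda$, and put $\eta=\covol(\Lambda)/|\omega|^2$.
Then $\log^+|j|=2\pi\eta+O(1)$. The \textbf{cusp discs} of $Y$ are the components of
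$\{\eta>2\}$ if $v$ is infinite, and of $\{|j|_v>1\}$ if $v$ is finite. Each is an
open disc around one cusp, disjoint from $\Sigma_v$, with parameter $q^{1/e}$ where
$e$ is the width of the cusp.

Consider a $p$-isogeny $E\to E'$, and put $a_v=\log^+|j(E)|_v$ and
$a_v'=\log^+|j(E')|_v$. If $v$ is finite, then $a_v'=pa_v$ or $a_v=pa_v'$. If $v$ is
infinite, the isogeny is given by lattices $\Lambda\subset\Lambda'$, and
$1/p\le\eta/\eta'\le p$. If the shortest vectors $\omega$ and $\omega'$ are
proportional, then $\eta/\eta'=p^{\pm1}$. Otherwise they span a sublattice of some
index $k$ in $\Lambda'$, so that $|\omega||\omega'|\ge k\covol(\Lambda')$ and
\begin{equation}\label{eq:lattice}
\eta\eta'\le p/k^2 .
\end{equation}

Now let $b$ be $1$ or an odd prime, with $p\nmid 2b$. Let $Y_b$ be the modular curve
of $\Gamma(2b)\cap\Gamma_0(p)$. Its Galois conjugates are isomorphic to it over
$X_0(p)$, so all infinite places may be treated alike. Let $w$ be the involution
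$\tau\mapsto-1/(p\tau)$, let $\varphi:Y_b\to X(2b)$ be the natural map, and put
$\varphi'=\varphi\circ w$. Both maps have degree $p+1$ and are \'etale away from the
cusps. Each has two points above every cusp, of ramification indices $1$ and $p$.
Every cusp of $Y_b$ is ramified for exactly one of the two maps.

\begin{lem}\label{lem:green}
There are $\kappa_v\ge0$, with $\sum_v\kappa_v=O_b((\log p)/p)$, such that on $Y_b$
\[
g_v(x,y)\ge-\kappa_v,\qquad |g_v(x,y)-g_v(wx,wy)|\le\kappa_v .
\]
\end{lem}
\begin{proof}
Let $u=\Delta(\tau)/\Delta(p\tau)$. The measures $\mu_v$ and $w^*\mu_v$ differ, up
to sign, by the Laplacian of
\[
\psi_v=n^{-1}\bigl(\log^+|j|_v-\log^+|j\circ w|_v+\log|u|_v\bigr).
\]
Their Green functions therefore differ by at most $4\sup|\psi_v|$. The functions $u$
and $u\circ w=p^{12}/u$ are integral over $\Z[j]$. Together with the $q$-expansions
on the cusp discs, this gives $n|\psi_v|\le 12\log|1/p|_v$ for finite $v$. For
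infinite $v$ we have $n\psi_v=6\log(p\eta/\eta')+O(1)=O(\log p)$. As $n>p$, the
second inequality follows.

For the first, the minimum principle in each variable reduces us to
$x,y\in\Sigma_v$.

Suppose that $v$ is finite. Every point of $\Sigma_v$ is the boundary point of a
cusp disc, and for $y\in\Sigma_v$ the function $g_v(\cdot,y)$ is constant on such a
disc. So it suffices to bound $g_v(c,\cdot)$ on $\Sigma_v$ for the cusps $c$. By
\eqref{eq:pull}, a weighted average of these functions is $n^{-1}\log^+|j|_v$, which
vanishes on $\Sigma_v$. Moreover,
\[
g_v(c,\cdot)-g_v(c',\cdot)=-\log|U|_v+\int\log|U|_v\,d\mu_v,
\]
where $U$ is a rational power of a modular unit with divisor $(c)-(c')$. It remains
to bound $\log|U|_v$ on $\Sigma_v$ for one choice of $U$.

As $e$ runs over the cusps of $X(2b)$, the divisors $\varphi^*(e)$ and
$\varphi'^*(e)$ are expressed in terms of the cusps of $Y_b$ by a matrix $pP_1+P_2$,
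where $P_1$ and $P_2$ are permutation matrices. Its inverse has entries $O(1/p)$.
Fix rational powers $u_e$ of units on $X(2b)$, with divisors
$(e)-j^*(\infty)/\deg j$. Since $u$ has divisor $j^*(\infty)-(j\circ w)^*(\infty)$,
we may take for $U$ a product of $u$, the $u_e\circ\varphi$ and the
$u_e\circ\varphi'$, with exponents $O_b(1/p)$. On $\Sigma_v$ both $|j|_v$ and
$|j\circ w|_v$ are at most $1$. There the last two kinds of factor have logarithms
$O_v(1)$, while $\bigl|\log|u|_v\bigr|\le12\log|1/p|_v$. This is the required bound.

Suppose that $v$ is infinite. Let $k_t$ be the hyperbolic heat kernel on the open
curve, whose area is $V=\pi n/3$. Put
\[
g^{\rm hyp}(x,y)=2\pi\int_0^\infty\bigl(k_t(x,y)-V^{-1}\bigr)\,dt,\qquad
P(x)=\int g^{\rm hyp}(x,\cdot)\,d\mu_v .
\]
Then $g_v(x,y)=g^{\rm hyp}(x,y)-P(x)-P(y)+\int P\,d\mu_v$. The function $nP$ is
pulled back from a fixed function at level one, so $P=O(1/n)$ on $\Sigma_v$. On
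$\Sigma_v$ we also have $k_1(x,x)=O(1)$, by comparison with level one. Selberg's
spectral gap $3/16$ \cite{Selberg} now gives $|k_t(x,y)-V^{-1}|=O(e^{-3t/16})$ for
$t\ge1$ and $x,y\in\Sigma_v$. Using this for $t\ge6\log n$, and $k_t\ge0$ for
smaller $t$, we obtain $g^{\rm hyp}(x,y)\ge-O((\log n)/n)$.
\end{proof}

\begin{lem}\label{lem:height}
For non-cuspidal points $x\ne y$ of $Y_1$,
\[
\langle x,y\rangle\le\frac{h(x)+h(y)+O(\log p)}{6(p+1)},\qquad
\langle x,x\rangle\ge\Bigl(\frac16-\frac2p\Bigr)h(x)-O(\log p).
\]
\end{lem}
\begin{proof}
Here $n=6(p+1)$, and the first inequality follows from \eqref{eq:neron} and
Lemma~\ref{lem:green}. Let $x'$ run over the other $p$ points in the fibre of
$\varphi$ through $x$. As $X(2)$ has genus zero, $[x]=-\sum[x']$. Hence
\begin{equation}\label{eq:self}
\langle x,x\rangle\ge\sum_v\sum_{x'}g_v(x,x')-\frac{h(x)}3 .
\end{equation}
With $a_v$, $a_v'$ attached to $E_x\to E_x'$, we claim that
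\begin{equation}\label{eq:fibre}
\sum_{x'}g_v(x,x')\ge\frac{p-1}{2p}\,a_v-\frac{a_v'}p-p\kappa_v-\log^+|p|_v-O_v(1).
\end{equation}
If $x$ is not in a cusp disc of width $2p$, then $a_v\le a_v'/p+O_v(1)$, and the
claim follows from Lemma~\ref{lem:green}. Otherwise, scale $q^{1/2p}$ to a parameter
$z$ identifying this disc with the unit disc. Then
$-2p\log|z(x)|_v=a_v+O_v(1)$, and the $x'$ include the points $\zeta z(x)$ with
$\zeta^p=1\ne\zeta$. By the minimum principle, $g_v(x,\cdot)+\kappa_v$ dominates the
Green function of the disc. Write $z=z(x)$. For finite $v$, the sum of that Green
function over the $p-1$ points is at least $-(p-1)\log|z|_v$. For infinite $v$ it is
\[
\sum_\zeta\log\left|\frac{1-\zeta|z|^2}{z(1-\zeta)}\right|
=\log\frac{1-|z|^{2p}}{1-|z|^2}-(p-1)\log|z|-\log p ,
\]
where the first term on the right is non-negative. This proves \eqref{eq:fibre}. Sum
it over $v$, and apply \eqref{eq:self} and \eqref{eq:paz}.
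\end{proof}

\section{Auxiliary level structure}

Lemma~\ref{lem:height} bounds $\langle x,y\rangle$ from above. The aim of this
section is a bound from below.

\begin{prop}\label{prop:orth}
Let $\varepsilon>0$, and let $p$ be sufficiently large in terms of $\varepsilon$. Let
$x\ne y$ be non-cuspidal points of $Y_1$ without CM. Suppose that they are not
opposite, and that $h(x),h(y)\ge\varepsilon\sqrt p$. Then
\[
\langle x,y\rangle\ge-\varepsilon\bigl(h(x)+h(y)\bigr).
\]
\end{prop}

Let $b\ge5$ be prime. The simple group $G=\PSL_2(\F_b)$ is the Galois group of both
$X(2b)\to X(2)$ and $Y_b\to Y_1$. As it has an element of order $b$, its proper
subgroups have index at least $b$.

Let $Z_b$ be the blow-up of $X(2b)^2$ at all pairs of cusps, and define $Z_1$ in the
same way from $X(2)^2$. The map $X(2b)\to X(2)$ is $z\mapsto z^b$ near each cusp, and
is \'etale elsewhere. It therefore induces a finite map $Z_b\to Z_1$. Let
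$D\subset Z_1$ be the strict transform of the diagonal. Its pull-back is
$\sum_{\gamma\in G}D_\gamma$, where $D_\gamma$ is the strict transform of
$\{z_1=\gamma z_2\}$. Two of these graphs meet only at pairs of cusps, and there
transversally. Thus \emph{the $D_\gamma$ are pairwise disjoint}.

Choose Weil functions $t_{\gamma,v}$ for the $D_\gamma$, with values in $[0,\infty]$;
we use the formalism of \cite{Silverman}. For an automorphism $\alpha$ of $G$ and a
quadruple $z=(z_1,z_2,z_3,z_4)$ of non-cuspidal points of $X(2b)$, put
\[
I_\alpha(z)=\sum_v\sum_{\gamma\in G}
\min\bigl(t_{\gamma,v}(z_1,z_2),\,t_{\alpha(\gamma),v}(z_3,z_4)\bigr).
\]

\begin{lem}\label{lem:local}
Let $p>b$, and define $\alpha$ by $w\gamma=\alpha(\gamma)w$ on $Y_b$. Let $x\ne y$ be
non-cuspidal points of $Y_1$, with lifts $\tilde x,\tilde y$ to $Y_b$. Put
$z=(\varphi\tilde x,\varphi\tilde y,\varphi'\tilde x,\varphi'\tilde y)$. Then
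\[
-\langle x,y\rangle\le I_\alpha(z)+\frac{4h(x)+4\sqrt p}{b}+O_b(\log p).
\]
\end{lem}
\begin{proof}
By \eqref{eq:neron} it suffices to bound $\sum_vg_v(x,y)$. Applying \eqref{eq:pull}
to $\varphi$, and using Lemma~\ref{lem:green}, we have
$g_v(\tilde x,\gamma\tilde y)\le g_v(z_1,\gamma z_2)+p\kappa_v$. Apply the same
inequality to $w\tilde x$ and $w\gamma\tilde y$, use the second part of
Lemma~\ref{lem:green}, and sum over $\gamma$. This gives
\begin{equation}\label{eq:min}
g_v(x,y)\le\sum_\gamma\min\bigl(g_v(z_1,\gamma z_2),\,g_v(z_3,\alpha(\gamma)z_4)\bigr)
+|G|(p+1)\kappa_v .
\end{equation}

The Green function of $X(2b)$ is a Weil function for the diagonal. Splitting off the
exceptional curves of $Z_b$, we may write
\[
g_v(z_1,\gamma z_2)=t_\gamma+e_\gamma+O_v(1),\qquad
g_v(z_3,\alpha(\gamma)z_4)=t_\gamma'+e_\gamma'+O_v(1).
\]
Here $t_\gamma$ and $t_\gamma'$ are the two terms in the definition of $I_\alpha$. The
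term $e_\gamma$ is zero unless $z_1$ and $\gamma z_2$ lie in the same cusp disc, in
which case it is $(2b)^{-1}\min_{i=1,2}\log|j(z_i)|_v$. The term $e'_\gamma$ is
defined similarly. So $e_\gamma\le a_v/2b$ and $e_\gamma'\le a_v'/2b$, where $a_v$,
$a_v'$ are attached to $x$. We have
\[
\min(t+e,t'+e')\le\min(t,t')+\min(t,e')+\min(e,t')+\min(e,e').
\]
The terms of the first kind add up to $I_\alpha(z)$. As the $D_\gamma$ are disjoint,
all but one of the $t_\gamma$ are $O_v(1)$, and the same holds for the $t_\gamma'$. So
the two middle kinds contribute at most $(a_v+a_v')/2b+O_v(1)$ at $v$.

It remains to bound $s_v=\sum_\gamma\min(e_\gamma,e_\gamma')$. The $\gamma$ with
$e_\gamma\neq0$ lie in one right coset of the stabilizer $W$ of the cusp near $z_1$,
which has order $b$. Likewise, those with $e'_\gamma\ne0$ lie in one right coset of a
subgroup $W'$ of order $b$. If $W\ne W'$, at most one $\gamma$ contributes, and
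$s_v\le a_v/2b$.

If $W=W'$, then $s_v\le\frac12\min(a_v,a_v')$. For finite $v$ this is at most
$(a_v+a_v')/p$. For infinite $v$, identify $G$ with $\PSL(\Lambda/b\Lambda)$ by the
level structure, and note that $\Lambda/b\Lambda=\Lambda'/b\Lambda'$. Then $W$ and $W'$
are the unipotent subgroups fixing $\omega$ and $\omega'$ respectively. So these vectors
are dependent modulo $b$. Either they are proportional, or \eqref{eq:lattice} holds with
$k\ge b$. In both cases
\[
s_v\le (a_v+a_v')/p+\pi\sqrt p/b+O(1).
\]

Altogether, the last three kinds of term contribute at most
$(2h(x)+2h(wx)+\pi\sqrt p)/b+O_b(1)$. The lemma follows from \eqref{eq:min} and
\eqref{eq:paz}.
\end{proof}

The quantity $I_\alpha$ no longer involves $p$. Let $B\subseteq X(2)^4$ be an
irreducible closed subvariety, with Legendre coordinates $\lambda_1,\dots,\lambda_4$.
Write $i\sim k$ if the elliptic curves with parameters $\lambda_i$ and $\lambda_k$ are
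isogenous over the algebraic closure of $\Qb(B)$. Call $B$ \textbf{admissible} if the
$\lambda_i$ are all non-constant and
\begin{enumerate}[label=(\alph*)]
\item $1\not\sim3$ and $2\not\sim4$;
\item the relations $1\sim4$ and $2\sim3$ do not both hold;
\item if $3\sim4$, then $\lambda_1\ne\lambda_2$ in $\Qb(B)$.
\end{enumerate}

\begin{lem}\label{lem:generic}
Let $B$ be admissible and $\delta>0$. Let $b$ be a sufficiently large prime. Then for
every irreducible component $B_b$ of the preimage of $B$ in $X(2b)^4$, and every
automorphism $\alpha$ of $G$, the inequality
\[
I_\alpha(z)\le\delta\sum_{i=1}^4h(z_i)+O(1)
\]
holds on a dense open subset of $B_b$.
\end{lem}
\begin{proof}
By (c), the rational map $B\dashrightarrow Z_1\times Z_1$ does not factor through
$D\times D$. Choose a normal projective model $\widetilde B$ of $B$ on which this map is
a morphism, and on which $D\times D$ pulls back to an effective Cartier divisor $\cE$.
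Choose $H$ on $\widetilde B$ with $H$ and $H+\cE$ very ample. On a dense open subset,
$h_H\le c_B\sum_i h(z_i)+O(1)$ for some constant $c_B$. None of these choices depends on
$b$.

Let $\widetilde B_b$ be the normalization of $\widetilde B$ in $\Qb(B_b)$. Its Galois
group is the stabilizer $M\subseteq G^4$ of $B_b$. We keep the names $H$ and $\cE$ for the
pull-backs. On $\widetilde B_b$, the divisor $\cE$ is the disjoint sum of the pull-backs
$\cE_{\gamma,\gamma'}$ of the $D_\gamma\times D_{\gamma'}$. The function $I_\alpha$ is a
height function for
\[
\cF=\sum_\gamma\cE_{\gamma,\alpha(\gamma)} .
\]
An element $m\in M$ sends the label $(\gamma,\gamma')$ to
$(m_1\gamma m_2^{-1},m_3\gamma'm_4^{-1})$. We claim that, for large $b$,
\begin{equation}\label{eq:spread}
\sum_{m\in M}m\cF\le\frac{|M|}{b}\,\cE .
\end{equation}
That is, if $\cE_{\gamma,\gamma'}\ne0$, then a proportion at most $1/b$ of the elements of
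$M$ carry $(\gamma,\gamma')$ to the graph of $\alpha$.

We first determine $M$. The index of its $i$th projection is at most the degree of the
algebraic closure of $\Qb(\lambda_i)$ in $\Qb(B)$. So for large $b$ all four projections are
onto. Since $G$ is simple and non-abelian, Goursat's lemma shows that $M$ is a product of
twisted diagonal copies of $G$, indexed by the blocks of a partition of $\{1,2,3,4\}$.

Suppose that $i$ and $k$ share a block for infinitely many $b$. Let $r_i$ and $r_k$ be the
monodromy representations in $\SL_2(\Z)$ of the two Legendre families, over a smooth open
subset of $B(\C)$. Every automorphism of $G$ is induced by $\PGL_2(\F_b)$. Hence
$(\tr r_i)^2\equiv(\tr r_k)^2$ modulo infinitely many primes, and so equality holds. Thus
$r_i\times r_k$ does not have Zariski dense image in $\SL_2\times\SL_2$, and the two rational
local systems become isomorphic on a finite cover. They are absolutely irreducible. By the
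theorem of the fixed part \cite[\S4]{Deligne}, the isomorphism therefore respects Hodge
structures, and $i\sim k$.

For large $b$, conditions (a) and (b) now leave two cases. In the first, some block is a
singleton. Then $M$ contains a whole factor of $G^4$, and the proportion in question is
$1/|G|$. In the second, $M=M_{12}\times M_{34}$ with both factors isomorphic to $G$, and
$1\sim2$, $3\sim4$. It then suffices to show that $M_{12}$ does not fix $\gamma$, for the orbit
of $\gamma$ will have at least $b$ elements.

Suppose that it does. Translating $B_b$ by $(1,\gamma,1,1)$, we may assume that $\gamma=1$ and
that $M_{12}$ is the diagonal. The image $C$ of $\widetilde B_b$ in the first factor $Z_b$ meets
$D_1$. It is the closure of the image of $\tau\mapsto(\tau,\beta\tau)$, where $\beta$ is a
primitive integer matrix whose determinant $\nu>0$ depends only on $B$. The matrix $\beta$ is
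determined up to sign and multiplication on either side by $\Gamma(2b)$. By (c),
$\beta\notin\Gamma(2)$. As $C$ is stable under the diagonal, $\beta$ commutes up to sign with
$\SL_2(\F_b)$ modulo $b$. This group is perfect, so $\beta$ is scalar modulo $b$.

If $C$ meets $D_1$ away from the cusps, we may choose $\beta$ to fix a point of the upper
half-plane. Then $0<4\nu-(\tr\beta)^2\le4\nu$, and this integer is divisible by $b^2$. That is
impossible for large $b$. If $C$ meets $D_1$ above a cusp, we may assume after conjugation by
$\SL_2(\Z)$ that the cusp is $\infty$, and that the branch is given by an upper triangular $\beta$.
In the coordinates $q^{1/2b}$, this branch is tangent to the diagonal only if
$\beta\tau-\tau$ is a constant in $2b\Z$. By primitivity $\beta\in\Gamma(2)$, a contradiction.
This proves \eqref{eq:spread}.

Let $r=\dim B$, and fix an integer $s\ge c_B/\delta$. By disjointness, $\OO(\cF)$ and $\OO(\cE)$
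have the same restriction to $\cF$. For $0\le i<sk$, multiplication by a general section of
$i(H+\cE)+(sk-i)H$ therefore embeds $\OO_\cF(kH-i\cF)$ in $\OO_\cF((s+1)kH)$. Filtering by the order
of vanishing along $\cF$, we find on $\widetilde B_b$ that
\begin{align*}
h^0(kH-sk\cF)&\ge h^0(kH)-sk\cdot h^0\bigl(\cF,(s+1)kH\bigr)\\
&=\frac{k^r}{r!}\Bigl(H^r-rs(s+1)^{r-1}H^{r-1}\cdot\cF\Bigr)+o(k^r).
\end{align*}
By \eqref{eq:spread}, $H^{r-1}\cdot\cF\le(H^{r-1}\cdot\cE)/b$, and the ratio
$(H^{r-1}\cdot\cE)/H^r$ is independent of $b$. So for large $b$ a multiple of $H-s\cF$ is linearly
equivalent to an effective divisor. Outside its support, $h_\cF\le h_H/s+O(1)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:orth}]
Attach to $(x,y)$ the point $Q=(\varphi x,\varphi y,\varphi'x,\varphi'y)$ of $X(2)^4$. We show, by
induction on the dimension of an irreducible closed subvariety $B$, that the proposition holds for the
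pairs with $Q\in B$ once $p$ is large in terms of $B$ and $\varepsilon$. The case $B=X(2)^4$ is the
assertion.

If $B$ is not admissible, there are no such pairs for large $p$. Indeed, by \eqref{eq:paz} the heights of
all four coordinates of $Q$ tend to infinity with $p$, so none can be constant. A relation $i\sim k$
specializes to a cyclic isogeny of fixed degree, which is prime to $p$ when $p$ is large. Failure of (a)
would thus give CM, and failure of (b) would make $x$ and $y$ opposite. If (c) fails, then $x$ and $y$ have
the same elliptic curve and level $2$ structure, and $E_x'\approx E_y'$. In the absence of CM, this forces
$x=y$.

Suppose that $B$ is admissible. Apply Lemma~\ref{lem:generic} with $\delta=\varepsilon/8$, taking $b$ so
large that also $(4+4/\varepsilon)/b\le\varepsilon/4$. There are finitely many $B_b$ and $\alpha$. Hence there
is a proper closed subset $B'\subset B$ such that, for $Q\in B\setminus B'$ and $p>b$,
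Lemma~\ref{lem:local} and \eqref{eq:paz} give
\[
-\langle x,y\rangle\le\frac\varepsilon2\bigl(h(x)+h(y)\bigr)+O_{B,\varepsilon}(\log p).
\]
As $h(x)\ge\varepsilon\sqrt p$, this suffices for large $p$. The induction hypothesis applies to the
components of $B'$.
\end{proof}

\section{The winding quotient}

We need the following case of the Birch and Swinnerton-Dyer conjecture.

\begin{thm}[Kolyvagin and Logachev \cite{KL}; Kato {\cite[Corollary 14.3]{Kato}}]\label{thm:KL}
Let $f$ be a newform of weight $2$ on $\Gamma_0(p)$, with associated abelian variety $A_f$. If
$L(f,1)\ne0$, then $A_f(\Q)$ is finite.
\end{thm}

\begin{prop}\label{prop:opposite}
Let $p$ be sufficiently large in terms of $d$. Then every non-cuspidal point of $X_0(p)$ of degree at most
$d$ without CM is opposite to one of its Galois conjugates.
\end{prop}
\begin{proof}
We first transfer our estimates to $X_0(p)$. The map $Y_1\to X_0(p)$ has degree $6$. By the projection
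formula, $\langle x,y\rangle=\sum_{\tilde y}\langle\tilde x,\tilde y\rangle$, where $\tilde x$ is one lift of
$x$ and $\tilde y$ runs over the lifts of $y$. Let $0<\varepsilon\le10^{-3}$, and let $p$ be large in terms of
$\varepsilon$. For non-cuspidal points of $X_0(p)$ without CM, Lemma~\ref{lem:height} gives
\begin{equation}\label{eq:up}
\langle x,y\rangle\le\frac{h(x)+h(y)+O(\log p)}{p+1}\qquad(x\ne y).
\end{equation}
If $h(x),h(y)\ge\varepsilon\sqrt p$ and $y$ is not opposite to $x$, then Lemma~\ref{lem:height} and
Proposition~\ref{prop:orth} give
\begin{equation}\label{eq:down}
\langle x,x\rangle\ge h(x)/7,\qquad \langle x,y\rangle\ge-6\varepsilon\bigl(h(x)+h(y)\bigr).
\end{equation}

Suppose now that $x$ is a counterexample to the proposition. Put $h=h(x)$; by \eqref{eq:GR},
$h\ge\sqrt p/(300d)$. Let $x_1,\dots,x_m$ be the conjugates of $x$, where $m\le d$, and let
\[
\Theta=\sum_i[x_i]\in J_0(p)(\Q)\otimes\R .
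\]
The real Hecke algebra is a product of copies of $\R$, indexed by the newforms $f=\sum a_n(f)q^n$. Its
elements are self-adjoint for the height pairing. Let $\mathcal L$ be the element with components $L(f,1)$. By
Theorem~\ref{thm:KL}, $\mathcal L\Theta=0$.

Put $R=100d$. Cutting the integral $L(f,1)=2\pi\int_0^\infty f(it)\,dt$ at $t=1/R$ gives
\[
L(f,1)=\sum_{n\ge1}\frac{a_n(f)}n\,e^{-2\pi n/R}-w_f\sum_{n\ge1}\frac{a_n(f)}n\,e^{-2\pi nR/p},
\]
where $w_f$ is the eigenvalue of $w$. We have $|a_n(f)|\le2n$ and $|a_{pn}(f)|=|a_n(f)|$. So we can choose $N$,
depending only on $d$, such that the terms with $n>N$ contribute at most $1/(8d)$ to the first sum. The terms
with $p\mid n$ contribute at most $1/p$ to the second. Set $\varepsilon=1/(1800dN^2)$ and assume
$p>\max(N,8d)$. Since $\langle\Theta,\Theta\rangle\le d^2\langle x,x\rangle$, we obtain
\begin{equation}\label{eq:zero}
0=\langle\mathcal L\Theta,[x]\rangle\ge \mathcal S_1-\mathcal S_2-\tfrac14\langle x,x\rangle,
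\end{equation}
where
\[
\mathcal S_1=\sum_{n\le N}\frac{e^{-2\pi n/R}}n\langle T_n\Theta,[x]\rangle,\qquad
\mathcal S_2=\sum_{p\nmid n}\frac{e^{-2\pi nR/p}}n\langle wT_n\Theta,[x]\rangle .
\]
For $p\nmid n$, the class $T_n[x_i]$ is a sum of $\sigma(n)$ classes $[y]$, where $\sigma$ is the sum of
divisors. Each of these points satisfies $E_y\approx E_{x_i}$ and $E_y'\approx E_{x_i}'$. By our assumption, none
of them is opposite to $x$. In particular, $wy\ne x$.

The points $y$ occurring in $\mathcal S_1$ satisfy $h/2\le h(y)\le2h$ for large $p$, by \eqref{eq:paz}. So
\eqref{eq:down} applies to all of them. The point $x$ itself occurs for $n=1$, with coefficient
$e^{-2\pi/R}\ge1/2$. Hence
\[
\mathcal S_1\ge\tfrac12\langle x,x\rangle-18\varepsilon dN^2h=\tfrac12\langle x,x\rangle-\frac h{100}.
\]

To $\mathcal S_2$ we apply \eqref{eq:up}, together with $h(wy)\le h+O(\log np)$. For $t=2\pi R/p$,
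\[
\sum_{n\ge1}\frac{\sigma(n)}ne^{-nt}=\sum_{k\ge1}\frac1{k(e^{kt}-1)}\le\frac{\zeta(2)}t=\frac{\pi p}{12R}.
\]
Inserting a factor $\log np$ multiplies this bound by $O(\log p)$. Therefore
\[
\mathcal S_2\le\frac d{p+1}\cdot\frac{\pi p}{12R}\bigl(2h+O(\log p)\bigr)\le\frac h{100}+O(\log p).
\]

Now \eqref{eq:zero} and \eqref{eq:down} give
$h/28\le\frac14\langle x,x\rangle\le h/50+O(\log p)$. Thus $h=O(\log p)$, which contradicts \eqref{eq:GR} for
large $p$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:split}}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Suppose that the image lies in the normalizer of a split Cartan subgroup. Then $E$ has two distinct subgroups
of order $p$ that are defined over an extension of degree at most $2$. They give points of $X_0(p)$ of degree
at most $2d$. For large $p$, Proposition~\ref{prop:opposite} makes each of these points opposite to one of its
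conjugates. This contradicts Lemma~\ref{lem:tree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $C_K\ge37$ so that every prime $p>C_K$ is unramified in $K$, and so that Theorems~\ref{thm:split}
and~\ref{thm:LV} apply. The determinant of $\rb_{E,p}$ is then surjective, so the image does not contain
$\SL_2(\F_p)$. By \cite[\S2]{Serre} and Theorem~\ref{thm:split}, three possibilities remain: the image lies in a
Borel subgroup, or it lies in the normalizer of a non-split Cartan subgroup, or its projective image is $A_4$,
$S_4$ or $A_5$.

Suppose that $E$ is potentially ordinary or potentially multiplicative at some $v\mid p$. It becomes semistable
over an extension of $K_v$ of ramification index at most $6$. The inertia group $I$ of this extension acts on
$E[p]$ with Jordan--H\"older factors $\chi$ and $1$ \cite[\S\S1.11--1.12]{Serre}, and $\chi|_I$ has order at
least $(p-1)/6>6$. So the image contains an element with eigenvalues $a$ and $1$, where $a\in\F_p^*$ has order
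greater than $6$. This excludes the second and third possibilities. In the first, Theorem~\ref{thm:LV} gives
$\theta^{12}=\chi^6$, while $\theta|_I$ is $1$ or $\chi|_I$. Either way $\chi^6|_I=1$, a contradiction. This
proves (i).

If $E$ is semistable at $v\mid p$, then by (i) it has good supersingular reduction there. As $v$ is unramified,
the image of inertia is a non-split Cartan subgroup \cite[Proposition 12]{Serre}. This excludes the first and
third possibilities, and proves (ii).
\end{proof}

\end{document}
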